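\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand\D{\mathcal{D}}
\newcommand\ml{\mathcal{L}}
\newcommand\mm{\mathcal{M}}
\newcommand\ma{\mathcal{A}}
\newcommand\mb{\mathcal{B}}
\newcommand\mo{\mathcal{O}}
\newcommand\tensor{\otimes}
\newcommand\Bun{\operatorname{Bun}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Tan{\operatorname{Tan}}
\newcommand\Fitt{\operatorname{Fitt}}
\newcommand\coker{\operatorname{coker}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Strange duality by interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth projective curve $X$ of genus $g\geq 1$, strange duality
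identifies the $\operatorname{SU}(r)$ theta functions of level $k$ with the
dual of the $\operatorname{U}(k)$ theta functions of level $r$. It was proved
by Belkale for generic $X$, and by Marian and Oprea for all $X$. We give a
short proof, for all $X$, by means of a Lagrange interpolation formula. The
proof does not use the Verlinde formula, Gromov--Witten invariants, conformal
blocks or any degeneration of the curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth connected complex projective curve of genus $g\geq 1$, and
let $r$ and $k$ be positive integers. Write $U_X(r)$ for the moduli space of
semi-stable bundles of rank $r$ and degree $0$ on $X$, and
$SU_X(r)\subset U_X(r)$ for the locus where the determinant is trivial. For a
line bundle $L$ of degree $g-1$, the condition $h^0(E\tensor L)\neq 0$ defines
a theta divisor on $SU_X(r)$. Its line bundle is the same for every $L$, and is
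denoted by $\ml$.

Write $U_X^*(k)$ for the moduli space of semi-stable bundles of rank $k$ and
degree $k(g-1)$. Here the condition $h^0(F)\neq 0$ defines a divisor
$\Theta_k$, whose line bundle we call $\mm$ in every rank. The tensor product
map $\tau_{k,r}:SU_X(r)\times U_X^*(k)\to U_X^*(kr)$ satisfies
\begin{equation}\label{square}
\tau_{k,r}^*\mm\cong\ml^k\boxtimes\mm^r
\end{equation}
(see \cite{DN}, and \cite{beau}, Section 8). Pulling back the equation of
$\Theta_{kr}$ therefore gives, up to a scalar, a linear map
\begin{equation}\tag{$\dagger$}
H^0(U_X^*(k),\mm^r)^*\to H^0(SU_X(r),\ml^k).
\end{equation}
Strange duality, conjectured in \cite{beau} and \cite{DT}, is the statement
that ($\dagger$) is bijective. The case $k=1$ is in \cite{BNR}, and the case
$r=2$ with $X$ generic is in \cite{abe}. For arbitrary $r$ and $k$ there are
the following proofs.
\begin{itemize}
\item Belkale \cite{bel} treats generic $X$. He degenerates to a rational nodal
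curve, and uses the factorization of conformal blocks and their relation to
quantum cohomology. In \cite{bel2} he passes to all $X$ using the Hitchin
connection.
\item Marian and Oprea \cite{MO} treat all $X$ directly. They count the points
of a finite Quot scheme by the Vafa--Intriligator formula, and match the answer
with the Verlinde formula. Theirs is the simplest earlier proof that we know.
\item Pauly \cite{pauly} deduces the duality for all $X$ from the genus $0$
theorem of Nakanishi and Tsuchiya, using factorization and the branching rules
of affine Lie algebras.
\end{itemize}

For $F\in U_X^*(k)$, restricting the equation of $\tau_{k,r}^*\Theta_{kr}$ to
$SU_X(r)\times\{F\}$ gives a section $\Theta_F$ of $\ml^k$, up to a scalar. It
vanishes at $E$ exactly when $h^0(E\tensor F)\neq 0$. The image of ($\dagger$)
is the span of these sections. We give a new proof of the main theorem of
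\cite{bel}, without the assumption that $X$ is generic.

\begin{theorem}\label{main}
For every $X$, the space $H^0(SU_X(r),\ml^k)$ is spanned by the sections
$\Theta_F$ with $F\in U_X^*(k)$.
\end{theorem}

We do not need to know beforehand that the two sides of ($\dagger$) have the
same dimension. This follows from the theorem (Section \ref{dimensions}), so we
also recover the bijectivity of ($\dagger$). Surveys of the subject can be
found in Beauville \cite{beau}, Pauly \cite{bourbaki} and Popa \cite{popa}.

\subsection{The main idea}
If a monic polynomial $p$ has distinct roots $z_1,\dots,z_n$, Lagrange's
formula for a polynomial $s$ of degree less than $n$ reads
$$s(z)=\sum_{a=1}^n\frac{s(z_a)}{p'(z_a)}\prod_{b\neq a}(z-z_b).$$
One can see in advance that the right side has no pole when roots collide. It
is a trace along the covering $(p,z_a)\mapsto p$, and the denominator $p'(z_a)$
is the Jacobian of this covering.

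We replace $p$ by a general bundle $T$ of rank $r+k$ and degree $k(g-1)$, and
its roots by its finitely many subbundles $V$ of rank $r$ and degree $0$. With
these as nodes, we write down an interpolating sum for any given theta function
$s$ (Equation ($\ddagger$) in Section \ref{outline}). The essential denominator
is the theta function of $V^*\tensor(T/V)$, and it divides the Jacobian of the
covering $(T,V)\mapsto T$. So the sum has no pole when subbundles collide.
Since the moduli space of $T$ is projective, this will force the sum to be
{\em independent of $T$}. It agrees with $s$ at the nodes, and the nodes sweep
out a dense set as $T$ moves. Hence it equals $s$. The nodes never have to be
counted.

Much of the setting is borrowed. The idea that the solutions of an enumerative
problem give a diagonal matrix of theta values is Belkale's
\cite{invariant,bel} (see \cite{DSW} for quivers). The use of these particular
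nodes on a smooth curve is due to Marian and Oprea \cite{MO}, as are the kernel
$\Delta$ of Section \ref{kernel} and Proposition \ref{restriction} with its
proof. Belkale, Kumar and Ressayre \cite{BKR} use the ramification divisor of a
universal intersection to bound a space of invariants, in a situation where the
covering is birational. Our contribution is the trace argument of Section
\ref{trace}, which we have not found in the literature. It takes the place of
both the Verlinde formula and the Vafa--Intriligator formula in \cite{MO}.

No result of these papers is assumed. We take for granted only the construction
and irreducibility of the moduli spaces and stacks of bundles, their
determinant line bundles, and the basic theory of Quot schemes and abelian
varieties (\cite{potier,DN,mumford}, and \cite{tu} for $g=1$). Three standard
lemmas are proved in the appendix.

\section{Determinant of cohomology}

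\subsection{Basic operations}\label{basic}
Let $Z$ be a variety or a smooth stack, $p:X\times Z\to Z$ the projection, and
$W$ a $Z$-flat coherent sheaf on $X\times Z$. Locally on $Z$, the complex
$Rp_*W$ is given by a map $\psi:W_0\to W_1$ of vector bundles. The line bundles
$\det W_0^*\tensor\det W_1$ glue to a line bundle $\D(W)$, which commutes with
base change and is multiplicative in exact sequences.

If $W$ has Euler characteristic $0$ on the fibers, then $\det\psi$ defines a
section $\sigma(W)$ of $\D(W)$. It vanishes at $z$ exactly when
$h^0(W_z)\neq 0$. Since $\coker\psi=R^1p_*W$, its zero scheme is defined by the
Fitting ideal $\Fitt_0(R^1p_*W)$. For a family of semi-stable bundles of slope
$g-1$, the pair $(\D(W),\sigma(W))$ is the pull-back of $\mm$ with its
canonical section. We denote that section by $\sigma$ as well.

\subsection{The theta kernel}\label{kernel}
Let $J=\Pic^0(X)$, and let $J[r]$ be its $r$-torsion subgroup. Fix a line
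bundle $L$ of degree $g-1$, general enough that
\begin{equation}\label{choice}
h^0(\eta\tensor L)=0\quad\text{for all }\eta\in J[r],
\end{equation}
and put $N=L^{1-k}$. For $(E,F)\in U_X(r)\times U_X^*(k)$ define
$$\Delta(E,F)=\sigma(E\tensor F)\cdot\sigma(\det E^*\tensor\det F\tensor N).$$
This is a section of the line bundle $\mathcal{K}$ on $U_X(r)\times U_X^*(k)$
obtained by pulling back $\mm\boxtimes\mm$ from $U_X^*(kr)\times U_X^*(1)$. The
second factor is included to make the following true (compare \cite{MO}, Lemma
1).

\begin{lemma}\label{split}
Let $\ma$ be the restriction of $\mathcal{K}$ to
$U_X(r)\times\{L^{\oplus k}\}$. Then $\mathcal{K}\cong\ma\boxtimes\mb$ for a
line bundle $\mb$ on $U_X^*(k)$.
\end{lemma}

\begin{proof}
By the see-saw theorem, it suffices to show that the restriction of
$\mathcal{K}$ to $U_X(r)\times\{F\}$ is independent of $F$. We may check this
on the stack of semi-stable bundles, because its structure sheaf pushes forward
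to that of $U_X(r)$. With $\mathcal{E}$ the universal bundle, the restriction
becomes
$$\D(\mathcal{E}\tensor F)\tensor\D(\det\mathcal{E}^*\tensor\det F\tensor N).$$
Given another bundle $F'$, write $\det F'\cong(\det F)(\sum n_xx)$. A class in
the Grothendieck group of $X$ is determined by its rank and determinant, so
$$[F']-[F]=\sum n_x[\mo_x]=[\det F'\tensor N]-[\det F\tensor N].$$
Replacing $F$ by $F'$ thus multiplies the first factor by
$\bigotimes(\det\mathcal{E}_x)^{-n_x}$ and the second by
$\bigotimes(\det\mathcal{E}_x)^{n_x}$. The product is unchanged.
\end{proof}

We fix such an isomorphism and set $H=H^0(U_X(r),\ma)$. Then
$\Delta\in H\tensor H^0(U_X^*(k),\mb)$. By \eqref{square}, $\ma$ restricts to
$\ml^k$ on $SU_X(r)$.

\section{Outline of the argument}\label{outline}

Put $n=r+k$. Theorem \ref{main} follows from two propositions, which are proved
in Sections \ref{trace} and \ref{fixed}.

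\begin{proposition}\label{interpolation}
A general semi-stable bundle $T$ of rank $n$ and degree $k(g-1)$ has finitely
many subbundles $V_1,\dots,V_m$ of rank $r$ and degree $0$. The bundles
$E_a=V_a^*$ and $F_a=T/V_a$ are semi-stable, and $\Delta(E_a,F_b)\neq 0$ if and
only if $a=b$. Every $s\in H$ satisfies
\begin{equation}\tag{$\ddagger$}
s=\sum_{a=1}^m\frac{s(E_a)\,\Delta(\,\cdot\,,F_a)}{\Delta(E_a,F_a)}.
\end{equation}
\end{proposition}

Each term of ($\ddagger$) is a well defined element of $H$: its numerator lies
in $\ma_{E_a}\tensor H\tensor\mb_{F_a}$, and its denominator in
$\ma_{E_a}\tensor\mb_{F_a}$.

\begin{proposition}\label{restriction}
The restriction map $H\to H^0(SU_X(r),\ml^k)$ is surjective.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
By ($\ddagger$), the sections $\Delta(\,\cdot\,,F_a)$ span $H$. So their
restrictions span $H^0(SU_X(r),\ml^k)$. On $SU_X(r)$ the second factor of
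$\Delta(\,\cdot\,,F_a)$ is constant, and the first factor is $\Theta_{F_a}$.
\end{proof}

\section{Reformulation in terms of a trace}\label{trace}

\subsection{The covering}
Let $S$ be the parameter space in the usual GIT construction of the moduli of
semi-stable bundles of rank $n$ and degree $k(g-1)$. It is a smooth irreducible
variety with an action of a general linear group $G$, and $[S/G]$ is the open
substack of semi-stable bundles in the stack $\Bun=\Bun_{n,k(g-1)}$ of all
bundles of this rank and degree. We write $T$ both for the universal bundle on
$X\times S$ and for a point of $S$. Define
$$\delta:S\to\Pic^{g-1}(X),\qquad T\mapsto\det T\tensor N.$$
The induced map $\bar\delta$ on the projective variety $S/\!\!/G$ is surjective
with connected fibers, so $\bar\delta_*\mo=\mo$. Hence
\begin{equation}\label{constant}
H^0(S,\mo(\delta^*\Theta_1))^G=H^0(\Pic^{g-1}(X),\mo(\Theta_1))=\mathbb{C}.
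\end{equation}
In other words, an invariant rational function on $S$ whose poles are bounded
by $\delta^*\Theta_1$ is constant.

The next lemma is a dimension count of a kind familiar in the study of maximal
subbundles (compare \cite{holla}).

\begin{lemma}\label{covering}
There is an open subset $S^o\subset S$, with complement of codimension at least
$2$, with the following properties. Let $\pi:P\to S^o$ be the (projective)
relative Quot scheme of sequences $0\to V\to T\to Q\to 0$ with $V$ of rank $r$
and degree $0$. Then:
\begin{enumerate}
\item[(a)] $P$ is smooth and irreducible, and $\pi$ is generically \'etale.
\item[(b)] At every point of $P$, both $V$ and $Q$ are semi-stable vector
bundles.
\item[(c)] The morphism $P\to U_X(r)$ given by $V^*$ is dominant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak{P}_d$ be the stack of bundles $T\in\Bun$ with a subbundle $V$ of
rank $r$ and degree $d$, and let $P_d=S\times_{\Bun}\mathfrak{P}_d$. The scheme
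$P_d$ is a $G$-torsor over an open substack of $\mathfrak{P}_d$. By Lemma
\ref{extensions} and Riemann--Roch, it is either empty, or smooth and
irreducible of dimension
$$\dim S+\chi(V^*\tensor Q)=\dim S-nd.$$

Consider the point $\mo^{\oplus r}\subset\mo^{\oplus r}\oplus L^{\oplus k}$ of
$\mathfrak{P}_0$. The tangent space $\Hom(V,Q)$ to the fiber of
$\mathfrak{P}_0\to\Bun$ vanishes there, by \eqref{choice}. The two stacks are
smooth of the same dimension, so the map is \'etale near this point. The image
of its \'etale locus is open, and meets $[S/G]$ because $\Bun$ is irreducible.
Thus $P_0$ is non-empty and generically \'etale over $S$.

By Lemma \ref{extensions}, the map
$(V,Q):P_0\to\Bun_{r,0}\times\Bun_{k,k(g-1)}$ is smooth. In particular it is
dominant. By Lemma \ref{unstable}, the closed set $Z\subset P_0$ where $V$ or
$Q$ is not semi-stable has codimension at least $2$.

Remove from $S$ the closures of the images of $Z$ and of the $P_d$ with $d>0$,
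and call the result $S^o$. Only finitely many of these $P_d$ are non-empty,
since $T$ is semi-stable. As $n\geq 2$, we have removed a set of codimension at
least $2$. A subsheaf of degree $0$ which is not a subbundle has a saturation
of positive degree, so no such subsheaf of rank $r$ occurs over $S^o$.
Therefore $P$ is a non-empty open subset of $P_0-Z$, and (a), (b) and (c)
follow.
\end{proof}

\subsection{Tangent spaces}
Let $R$ be the ramification divisor of $\pi$, that is, the divisor of the
determinant of $d\pi:\Tan_P\to\pi^*\Tan_S$. Let $0\to V\to T\to Q\to 0$ now
denote the universal sequence on $X\times P$, and $p$ the projection to $P$.

\begin{lemma}\label{jacobian}
The section $\sigma(V^*\tensor Q)$ is non-zero, and its divisor is at most $R$.
\end{lemma}

\begin{proof}
Consider the composite
$$\kappa:\pi^*\Tan_S\to R^1p_*(T^*\tensor T)\to R^1p_*(V^*\tensor Q).$$
The first arrow is the pull-back of the Kodaira--Spencer map of $S$ (on a
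curve, $R^1p_*$ commutes with base change). It is surjective because $S\to\Bun$
is smooth. The second is surjective because $R^1p_*$ is right exact.

We claim that $\kappa\circ d\pi=0$. Let $\partial$ be a local vector field on
$P$. The Kodaira--Spencer class of $d\pi(\partial)$ is represented by the
cocycle $(\partial g_{ij})g_{ij}^{-1}$, where the $g_{ij}$ are transition
matrices for $T$ on $X\times P$. Choose local frames of $T$ that extend frames
of $V$. Then the $g_{ij}$ are block upper triangular, and so is the cocycle.
Its image in $V^*\tensor Q$ is therefore zero, as claimed.

So $R^1p_*(V^*\tensor Q)$ is a quotient of $\coker d\pi$, and locally on $P$
$$(\det d\pi)=\Fitt_0(\coker d\pi)\subseteq\Fitt_0\bigl(R^1p_*(V^*\tensor Q)\bigr)
=\bigl(\sigma(V^*\tensor Q)\bigr).$$
Thus $\sigma(V^*\tensor Q)$ divides $\det d\pi$, which is non-zero by Lemma
\ref{covering} (a).
\end{proof}

\subsection{Proof of Proposition \ref{interpolation}}
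By Lemma \ref{covering} (b), we can pull $\Delta$ back to $P$ along $(V^*,Q)$.
Since $\det V\tensor\det Q=\det T$, we get
\begin{equation}\label{diagonal}
\Delta(V^*,Q)=\sigma(V^*\tensor Q)\cdot\sigma(\det T\tensor N).
\end{equation}
By Lemma \ref{jacobian}, the divisor of this section is at most
$R+\pi^*\delta^*\Theta_1$.

Let $S'$ be the complement of $\pi(R)\cup\delta^{-1}(\Theta_1)$ in $S^o$. It is
a dense open set, over which $\pi$ is finite and \'etale. For $T\in S'$, let
$V_1,\dots,V_m$ be the points of $\pi^{-1}(T)$. We have just seen that
$\Delta(E_a,F_a)\neq 0$. If $a\neq b$, then $V_a\not\subset V_b$, as the two
have the same rank and degree. So $V_a\to T\to T/V_b$ is a non-zero section of
$E_a\tensor F_b$, and $\Delta(E_a,F_b)=0$. It remains to prove ($\ddagger$) for
$T\in S'$.

Fix $s\in H$, and consider the rational function
$$h=\frac{s(V^*)\,\Delta(\,\cdot\,,Q)}{\Delta(V^*,Q)}$$
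on $P$, with values in the finite dimensional vector space $H$. The value of
its trace $\Tr_\pi h$ at $T\in S'$ is the right side of ($\ddagger$). This
depends only on the isomorphism class of $T$, so $\Tr_\pi h$ is $G$-invariant.

The numerator of $h$ is regular, so the poles of $h$ are bounded by
$R+\pi^*\delta^*\Theta_1$. By Lemma \ref{abel}, applied to each coordinate of
$h$, the poles of $\Tr_\pi h$ on $S^o$ are bounded by $\delta^*\Theta_1$. The
same bound holds on $S$, since $S-S^o$ contains no divisor. By
\eqref{constant}, $\Tr_\pi h$ is a constant $s'\in H$.

Thus the right side of ($\ddagger$) equals $s'$ for every $T\in S'$. When we
evaluate it at $E_b$, only the term $a=b$ survives, and we find
$s'(E_b)=s(E_b)$. So $s'$ and $s$ agree on the image of $\pi^{-1}(S')$ in
$U_X(r)$. This image is dense by Lemma \ref{covering} (c), and hence $s'=s$.
\qed

\section{Bundles with trivial determinant}\label{fixed}

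\subsection{Proof of Proposition \ref{restriction}}
We follow \cite{MO}, Section 4. The tensor product map
$t:SU_X(r)\times J\to U_X(r)$ is the base change of the multiplication
$[r]:J\to J$ along $\det$. It is therefore finite and \'etale. Let
$\theta\subset J$ be the theta divisor
$\{\xi\mid h^0(\xi^{-1}\tensor L)\neq 0\}$, and let $\mathcal{N}$ be the
pull-back of $\mm^r$ under $\xi\mapsto(\xi\tensor L)^{\oplus k}$. By
\eqref{square} and the definition of $\ma$,
$$t^*\ma\cong\ml^k\boxtimes\bigl(\mathcal{N}\tensor[r]^*\mo(\theta)\bigr).$$
By \eqref{choice}, $\theta$ misses $J[r]$, and the section $v=\sigma^r$ of
$\mathcal{N}$ does not vanish at $0$.

The sheaf $[r]_*\mo_J$ is the direct sum of the $r$-torsion line bundles on
$J$. Since $\theta$ is a principal polarization, it follows that
$$[r]_*[r]^*\mo(\theta)\cong\bigoplus_{\eta\in J[r]}\mo(\theta+\eta).$$
None of the translates $\theta+\eta$ contains $0$, so the global sections of
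this bundle generate its fiber at $0$. That fiber is the sum of the fibers of
$[r]^*\mo(\theta)$ at the points of $J[r]$. Hence $[r]^*\mo(\theta)$ has a
section $u$ which is non-zero at $0$ and zero on the rest of $J[r]$.

Given $s\in H^0(SU_X(r),\ml^k)$, form $\Tr_t(s\boxtimes vu)\in H$. Its value at
$E\in SU_X(r)$ is a sum over the points $(E\tensor\eta^{-1},\eta)$ with
$\eta\in J[r]$, and only $\eta=0$ contributes. So it restricts to a non-zero
scalar multiple of $s$. \qed

This completes the proof of Theorem \ref{main}.

\subsection{Bijectivity of ($\dagger$)}\label{dimensions}
Put $M(r,k)=h^0(SU_X(r),\ml^k)$. We recall the proof of a formula of Donagi and
Tu \cite{DT}:
\begin{equation}\label{donagitu}
k^g\,h^0(U_X^*(k),\mm^r)=r^g\,M(k,r).
\end{equation}
The $k$th power map $\rho:\Pic^{g-1}(X)\to\Pic^{k(g-1)}(X)$ is \'etale of
degree $k^{2g}$, and its base change along $\det$ is $\tau_{1,k}$. Let
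$W=\det_*(\mm^r)$. By \eqref{square} and flat base change, $\rho^*W$ is a sum
of $M(k,r)$ copies of $\mo(kr\Theta_1)$. Being a summand of $\rho_*\rho^*W$,
the sheaf $W$ has no higher cohomology. So
$h^0(W)=k^{-2g}\chi(\rho^*W)=k^{-2g}(kr)^gM(k,r)$, which is \eqref{donagitu}.

By Theorem \ref{main}, ($\dagger$) is surjective. With \eqref{donagitu} this
gives $k^gM(r,k)\leq r^gM(k,r)$. Exchanging $r$ and $k$ gives the opposite
inequality. So the two sides of ($\dagger$) have equal dimension, and
($\dagger$) is an isomorphism.

\subsection{Examples}
Proposition \ref{interpolation} shows that the $\Delta(\,\cdot\,,F_a)$ form a
basis of $H$, so $m=\dim H$. In \cite{MO} this equality is obtained by
evaluating both sides. For $r=1$, the bundle $\ma$ is numerically $n$ times the
principal polarization of $J$. We recover the known number $m=n^g$ of maximal
line subbundles (\cite{holla}, Corollary 4.3).

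Suppose in addition that $g=1$. Then $T$ is a sum of line bundles
$z_1,\dots,z_n\in J$, and these are the nodes. Let $\vartheta$ be the odd
Jacobi theta function, and let $\lambda$ represent $\det T\tensor N$. In the
variable $z=E^*$, Equation ($\ddagger$) is the classical interpolation formula
for elliptic theta functions of order $n$:
$$s(z)=\sum_{a=1}^n s(z_a)\,\frac{\vartheta(z-z_a+\lambda)}{\vartheta(\lambda)}
\prod_{b\neq a}\frac{\vartheta(z-z_b)}{\vartheta(z_a-z_b)}.$$

\appendix
\section{Some standard results on vector bundles and traces}

\subsection{Vector bundles on curves}
The stack $\Bun_{a,d}$ of bundles $V$ of rank $a$ and degree $d$ on $X$ is
smooth and irreducible, of dimension $-\chi(V^*\tensor V)$.

\begin{lemma}\label{extensions}
Let $\mathfrak{P}$ be the stack of exact sequences $0\to V\to T\to Q\to 0$ with
$V\in\Bun_{a,d}$ and $Q\in\Bun_{b,e}$. Then $\mathfrak{P}$ is irreducible and
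smooth over $\Bun_{a,d}\times\Bun_{b,e}$, and
$$\dim\mathfrak{P}=\dim\Bun_{a+b,d+e}+\chi(V^*\tensor Q).$$
\end{lemma}

\begin{proof}
The fiber over $(V,Q)$ is $[\Ext^1(Q,V)/\Hom(Q,V)]$. More precisely, if a map
of vector bundles $W_0\to W_1$ represents $Rp_*(Q^*\tensor V)$ over an affine
chart, then $\mathfrak{P}$ is $[W_1/W_0]$ over that chart (see \cite{GHS},
Section 3). So the projection is smooth and surjective, with irreducible fibers
of dimension $-\chi(Q^*\tensor V)$. The dimension formula follows from
\[
\chi(T^*\tensor T)=\chi(V^*\tensor V)+\chi(Q^*\tensor Q)+\chi(Q^*\tensor V)
+\chi(V^*\tensor Q).\qedhere
\]
\end{proof}

\begin{lemma}\label{unstable}
If $\mu$ is an integer, the bundles which are not semi-stable have codimension
at least $2$ in $\Bun_{c,c\mu}$.
\end{lemma}

\begin{proof}
Such a bundle $T$ has a subbundle $V$ of some rank $a$, with $0<a<c$, and of
some degree $d\geq a\mu+1$. For $Q=T/V$, Riemann--Roch gives
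$$\chi(V^*\tensor Q)=-c(d-a\mu)-a(c-a)(g-1)\leq -c\leq -2.$$
Over a smooth chart of finite type only finitely many pairs $(a,d)$ occur. By
Lemma \ref{extensions}, each contributes a locus of codimension at least $2$.
\end{proof}

\subsection{Traces}
For a generically finite dominant map $\pi:P\to S$ of varieties, the trace
$\Tr_\pi h$ of a rational function $h$ on $P$ is the rational function on $S$
obtained by summing $h$ over general fibers. The next lemma is the classical
fact that the trace of a holomorphic form of top degree is holomorphic (see for
example \cite{griffiths}).

\begin{lemma}\label{abel}
Let $\pi:P\to S$ be a proper, generically \'etale morphism of smooth
irreducible complex varieties, with ramification divisor $R$. Let $B$ be an
effective divisor on $S$. If the poles of $h$ are bounded by $R+\pi^*B$, then
the poles of $\Tr_\pi h$ are bounded by $B$.
\end{lemma}

\begin{proof}
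The statement is local on $S$. After multiplying $h$ by an equation of $B$, we
may assume $B=0$. It is enough to show that $\Tr_\pi h$ is regular at a general
point $y$ of any prime divisor $Y\subset S$.

Each component of $\pi^{-1}(Y)$, with its reduced structure, is either
generically \'etale over $Y$ or maps into a proper closed subset of $Y$. So
$\pi^{-1}(y)$ is finite, and near each of its points $\pi$ has the form
$$(z_1,z_2,\dots,z_\ell)\mapsto(z_1^e,z_2,\dots,z_\ell)$$
in suitable analytic coordinates. By properness, $\Tr_\pi h$ is near $y$ the
sum of the traces along these local maps. In such coordinates $R$ is defined by
$z_1^{e-1}$, so $h=\sum_{j>-e}c_j(z_2,\dots,z_\ell)z_1^j$. Summing over the
substitutions $z_1\mapsto\zeta z_1$ with $\zeta^e=1$ kills all terms except
those with $e\mid j$, and these have $j\geq 0$.
\end{proof}

\end{document}
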